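\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{CorC}{Corollary C}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Symb}{{\rm Symb}}
\newcommand{\ord}{{\rm ord}}
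\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Nonvanishing of $\Lambda$-adic heights of Heegner cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a $p$-ordinary newform of square-free level and arbitrary even weight, and let $K$ be an imaginary quadratic field. We bound the order of vanishing of the two-variable $p$-adic $L$-function of $f/K$ along the anticyclotomic locus. Under the classical Heegner hypothesis the order is exactly one on some branch above each character of the genus subgroup. For split $p$, Heegner cycles therefore have nonzero cyclotomic $p$-adic height at almost all characters of that branch. For certain pairs $(K,p)$ this proves, in every even weight, the nonvanishing predicted by Mazur and Rubin over the anticyclotomic $\bZ_p$-extension. The proof extracts an Eisenstein series of critical slope from a first moment of the $p$-adic $L$-function, and uses no transcendence theory.
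\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $f=\sum_{n\geqslant1}a_nq^n\in S_k(\Gamma_0(N))$ be a newform of even weight $k\geqslant 2$. Let $K$ be an imaginary quadratic field of discriminant $-D$ prime to $N$, with quadratic character $\epsilon$. Fix an odd prime $p\nmid N$ and embeddings of $\overline\bQ$ into $\bC$ and $\overline\bQ_p$. Our standing hypotheses are
\begin{equation}
\textrm{$N$ is square-free and $a_p$ is a $p$-adic unit.}\tag{H}
\end{equation}
Write $\nu$ for the number of prime factors of $N$ that are inert in $K$. The classical Heegner hypothesis is the condition $\nu=0$.

Let $\cG$ be the Galois group over $K$ of the union of the ring class fields of $p$-power conductor, and let $\Delta$ be its torsion subgroup. The quotient $\cG/\Delta$ belongs to the anticyclotomic $\bZ_p$-extension $K_\infty^{\rm ac}$. By a \emph{branch} we mean the set of continuous $p$-adic characters of $\cG$ with a given restriction to $\Delta$. The \emph{genus subgroup} $\Delta_0\subseteq\Delta$ is generated by the Frobenius elements of the ramified primes of $K$ not dividing $p$; it is killed by $2$.

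Attached to $f$ and $K$ is a two-variable $p$-adic $L$-function, which we expand as
\[
L_p(f/K,\chi,s)=L_{p,0}(\chi)+L_{p,1}(\chi)\,s+\cdots.
\]
Here $\chi$ is a character of $\cG$ and $s$ is the cyclotomic variable, with $s=0$ the central point. For even $\nu$ the functional equation gives $L_{p,0}=0$, and the $\Lambda$-adic Gross--Zagier formula identifies $L_{p,1}$ with the cyclotomic height of a family of Heegner classes. Extending the formula of Perrin-Riou \cite{PR}, Howard \cite{Ho} proved this for $k=2$ and $\nu=0$. Castella \cite{Ca} used Beilinson--Flach elements to obtain it, as an equality of ideals, for elliptic curves with $\nu>0$. General versions, including higher weight, are due to Disegni \cite{D1,D2}; see also \cite{Ne,BN}.

These formulas leave open whether their two sides are nonzero. The Heegner classes themselves are generically nonzero by Cornut \cite{Co}, Vatsal \cite{Va} and Castella--Hsieh \cite{CH}, but $p$-adic heights have no positivity. Their nonvanishing along the tower is a generic form of Schneider's conjecture \cite{Sc}, and over $K_\infty^{\rm ac}$ it is part of the height conjecture of Mazur and Rubin \cite{MR}. Our main result is the following.

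\begin{ThmA}
Assume {\rm (H)}, and let $\chi_0$ be a character of $\Delta_0$.
\begin{enumerate}
\item There is a branch above $\chi_0$ on which
\[
\ord_{s=0}\,L_p(f/K,\chi,s)\leqslant 1+\nu
\]
for all but finitely many $\chi$. In particular, if $\nu=0$ then $L_{p,1}\neq0$, and the order is exactly $1$ for all but finitely many $\chi$ on this branch.
\item Let $s_0\in\bZ_p$ be such that $2s_0$ is not an integer in $[2-k,k-2]$; for instance, $s_0$ may be any noncritical integer. There is a branch above $\chi_0$ on which $L_p(f/K,\chi,s_0)\neq0$ for all but finitely many $\chi$.
\end{enumerate}
\end{ThmA}

The prime $p$ may be split, inert or ramified in $K$, and nothing is assumed about the residual representation. Let $V$ be the self-dual twist of the Galois representation of $f$.

\begin{ThmB}
Assume {\rm (H)}, that $\nu=0$, and that $p$ splits in $K$. Above every character of $\Delta_0$ there is a branch with the following property. For all but finitely many finite order $\chi$ on it, there are Heegner classes $z_\chi\in H^1_f(K,V\otimes\chi)$ and $z_{\chi^{-1}}\in H^1_f(K,V\otimes\chi^{-1})$ whose canonical cyclotomic height pairing satisfies
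\[
\langle z_\chi,z_{\chi^{-1}}\rangle^{\rm cyc}\neq0.
\]
\end{ThmB}

When $\Delta=\Delta_0$, these results cover every branch.

\begin{CorC}
Let $(K,p)$ be $(\bQ(i),5)$ or $(\bQ(\sqrt{-3}),7)$, or let $p=3$ split in a field $K$ whose class group is killed by $2$. For every $f$ satisfying {\rm (H)} with $\nu=0$, the restriction of $L_{p,1}$ to the characters of ${\rm Gal}(K_\infty^{\rm ac}/K)$ is nonzero, and the conclusion of Theorem~B holds for all but finitely many finite order characters of $\cG$.
\end{CorC}

The results of this kind that we know in the literature concern forms with complex multiplication. They are due to Rubin (in the appendix to \cite{AH}) and Burungale--Disegni \cite{BuD}, and depend on Bertrand's transcendence theorem \cite{Be} or on Katz $p$-adic $L$-functions. Our forms never have complex multiplication. For such forms one can compare the heights attached to the two roots of the Hecke polynomial and conclude that one of them is nonzero \cite{BPS,AKS}, but this does not single out the canonical height.

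We do not prove all that is expected. When $\Delta\neq\Delta_0$ we cannot prescribe the branch, so the conjecture of Mazur and Rubin remains open for general $(K,p)$. When $\nu>0$, which is the setting of \cite{Ca}, the expected generic order is $0$ or $1$, and we only obtain the bound $1+\nu$.

The proof is a $p$-adic version of a first moment calculation. For complex heights, the average over ring class characters has a main term given by a symmetric square $L$-value; see \cite{Te}. We realize $L_p$ by a measure-valued modular symbol over $K$ and restrict this symbol to $\bP^1(\bQ)$, with a twist by an auxiliary character $\kappa$. This produces an overconvergent modular symbol $\Phi$ of weight $2k-2$. Suitable averages of $L_p$ over $\chi$ are then the Mellin transforms of the iterates $U_p^n\Phi$. The main term comes from an Eisenstein series with $U_p$-eigenvalue $p^{2k-3}$. It is $p$-adically small, so no estimate can detect it, but a spectral projector isolates it exactly. For almost all $\kappa$ it is the product of a nonzero complex $L$-value, explicit Euler factors, and the $p$-adic $L$-function of the Eisenstein series, which has at most a simple zero at the centre.

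The restriction of Bianchi classes to modular curves underlies the work of Ghate \cite{Gh} and Loeffler--Williams \cite{LW} on Asai $L$-functions. The $p$-adic $L$-functions of critical Eisenstein series were determined by Bella\"iche--Dasgupta \cite{BD}. We need a variant of their result with nebentypus at $p$. We prove it in \S\ref{sec:eis}, following their idea of comparing with the partial modular symbols of Darmon--Dasgupta \cite{DD}.

\section{$p$-adic $L$-functions}

Put $j=k-2$, an even integer, and let $\alpha$ be the unit root of $X^2-a_pX+p^{k-1}$. Set $\delta=\sqrt{-D}$, $\be(z)=\exp(2\pi i\,{\rm Tr}(z/\delta))$ and $\cO_p=\cO_K\otimes\bZ_p=\bZ_p\oplus\bZ_p\delta$. We write $\bN$ for the norm and $\langle\cdot\rangle$ for the projection $\bZ_p^\times\to1+p\bZ_p$. Coefficients lie in a finite extension $L$ of $\bQ_p$, enlarged when necessary.

A \emph{symbol} on a set $\cC$ of cusps is a function $\phi$ of pairs of elements of $\cC$ such that $\phi\{r,r'\}+\phi\{r',r''\}=\phi\{r,r''\}$. Matrices act on functions on the right, and on linear functionals by $(\gamma\lambda)(g)=\lambda(g|\gamma)$. We put $(\gamma^*\phi)\{r,r'\}=\gamma^{-1}\phi\{\gamma r,\gamma r'\}$.

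\subsection{Bianchi modular symbols}

Define $a(\mathfrak a)$ by letting $\sum a(\mathfrak a)\bN\mathfrak a^{-s}$ be the series $L(f/K,s)$, with the Euler factor at each $\mathfrak q\mid p$ replaced by $(1-\alpha^{\deg\mathfrak q}\bN\mathfrak q^{-s})^{-1}$. For an integral ideal $\fd$ prime to $Np$ and $0\neq\beta\in\cO_K$, put
\[
A_\fd(\beta)=\bN\fd^{k/2}\,a(\beta\fd^{-1}),
\]
understood to be zero if $\beta\notin\fd$. Let $D_0$ be the product of the primes $\ell\neq p$ dividing $D$. For $d\mid D_0$ or a prime $\ell\mid D_0$, we write $\fd$ or $\fl$ for the ideal of that norm.

Let $P_K$ be the space of polynomials in $x,y$ of degree at most $j$ in each variable, with the action
\begin{equation}\label{eq:actK}
(Q|\gamma)(x,y)=(\bN\det\gamma)^{-j/2}(cx+d)^j(\bar cy+\bar d)^jQ(\gamma x,\bar\gamma y),\qquad\gamma=\smat abcd\in{\rm GL}_2(K).
\end{equation}

\begin{prop}\label{prop:bianchi}
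There are symbols $\psi_\fd$ on $\bP^1(K)$ with values in $P_K^\vee$, whose values on monomials lie in a number field and have bounded denominators at $p$, with the following properties.
\begin{enumerate}
\item $\gamma^*\psi_\fd=\psi_\fd$ for all $\gamma\in{\rm GL}_2(\cO_K)$ with lower left entry in $Np\fd$.
\item Let $\bN\fd=d\mid D_0$, let $\ell\mid Nd$, and let $W\in M_2(\cO_K)$ have determinant $\ell$, diagonal entries divisible by $\ell$, and lower left entry divisible by $Ndp$. Then $W^*\psi_\fd=\omega_\ell\psi_\fd$, where $\omega_\ell=\epsilon(\ell)$ for $\ell\mid N$ and $\omega_\ell=1$ for $\ell\mid d$.
\item $\sum_{b\in\cO_K/p}\psi_\fd\{\frac{r-b}p,\frac{r'-b}p\}(Q(px+b,py+\bar b))=\alpha^2\psi_\fd\{r,r'\}(Q)$.
\item For $0\leqslant i\leqslant j$ there is a constant $C_i\in\bC^\times$, independent of $\fd$ and $r\in K$, such that
\[
\psi_\fd\{r,\infty\}\bigl((x-r)^i(y-\bar r)^i\bigr)=C_i\sum_{\beta\neq0}\frac{A_\fd(\beta)\be(\beta r)}{\bN\beta^{i+1}},
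\]
the series being defined by analytic continuation.
\end{enumerate}
If $k=2$, then $\psi_\fd$ is obtained by integrating a closed $1$-form $\varpi_\fd$ on hyperbolic space $\{(z,h):z\in\bC,\ h>0\}$. This form is invariant under the group in {\rm(1)} and decays rapidly at the cusps, and its $dh$-component is a fixed nonzero multiple of
\begin{equation}\label{eq:bessel}
\sum_{\beta\neq0}A_\fd(\beta)\,hK_0(4\pi|\beta|h/\sqrt D)\,\be(\beta z).
\end{equation}
\end{prop}

\begin{proof}
As $N$ is square-free, $f$ has no complex multiplication. Its base change to $K$ is therefore cuspidal, of conductor $N\cO_K$ and trivial central character. Take the ordinary $p$-stabilization of the new vector and its old form attached to $\fd$, scaled so that its Fourier coefficients on the identity component are the $A_\fd(\beta)$. Let $\psi_\fd$ be the Eichler--Shimura--Harder symbol of this form, divided by a period independent of $\fd$. Algebraicity, properties (1), (3) and (4), and \eqref{eq:bessel} are the standard properties of this symbol; see \cite{Hi,Gh,Wi}, and \cite{CW} for $k=2$.

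For (2), suppose first that $\ell\mid N$. Then $W$ acts as the product of the Atkin--Lehner involutions at the primes above $\ell$. If $\ell$ splits, the two signs are equal. If $\ell$ is inert, the local component is the untwisted Steinberg representation, whose sign is $-1$. Now let $\ell\mid d$. The local vector at $\fl$ is fixed by the maximal compact subgroup of matrices with integral diagonal, upper right entry in $\fl^{-1}$, lower left entry in $\fl$, and unit determinant. This group contains $W$ divided by a uniformizer.
\end{proof}

\subsection{The two-variable $p$-adic $L$-function}

We recall the modular symbol construction of \cite{Ha,Wi}. Regard $x$ and $y$ as the functions on $\cO_p$ given by the two embeddings of $K$ in $L$. There is a symbol $\Psi_\fd$, valued in bounded measures on $\cO_p$, such that for $Q\in P_K$ and $b\in\cO_K$
\begin{equation}\label{eq:Psi}
\int_{b+p^n\cO_p}Q\,d\Psi_\fd\{r,r'\}=\alpha^{-2n}\psi_\fd\Bigl\{\frac{r-b}{p^n},\frac{r'-b}{p^n}\Bigr\}\bigl(Q(p^nx+b,p^ny+\bar b)\bigr).
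\end{equation}
Indeed, the right side is additive by Proposition~\ref{prop:bianchi}(3), and for $Q=1$ it is bounded. The case of general $Q$ follows from Riemann sums. Clearly $\Psi_\fd$ satisfies (3) for all continuous functions $Q$. It also satisfies (1) and (2) for the action \eqref{eq:actK}, because for $\gamma$ as in (1) or (2) we have
\begin{equation}\label{eq:coset}
\gamma\smat{p^n}b01=\smat{p^n}{b'}01\gamma_1,\qquad b'\equiv\gamma b\pmod{p^n},
\end{equation}
with $\gamma_1$ of the same kind as $\gamma$.

Let $\mu_\fd$ be the restriction of $(\bN z)^{j/2}\Psi_\fd\{0,\infty\}$ to $\cO_p^\times$; it is invariant under $\cO_K^\times$. Let $z\mapsto[z]$ be the map from $\cO_p^\times$ to the ray class group of conductor $p^\infty$ that extends $\beta\mapsto\beta\cO_K$. Define a measure $\cL$ on the ray class group by requiring that, on the coset of $\fd$, it be the image of $\mu_\fd$ under $z\mapsto\fd[z]$. By Proposition~\ref{prop:bianchi}(4) with $i=j/2$, this does not depend on the representative $\fd$. The same formula shows that a finite order character $\eta$ of conductor $p^n\cO_K$, with $n\geqslant1$, satisfies
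\[
\int\eta\,d\cL=|\cO_K^\times|\,C_{j/2}\Bigl(\frac{p^{j}}{\alpha^{2}}\Bigr)^n\Bigl(\sum_{b\in(\cO_K/p^n)^\times}\eta([b])\be(-b/p^n)\Bigr)L(f/K,\eta^{-1},k/2).
\]
These values determine $\cL$, which is thus the usual $p$-adic $L$-function of $f/K$. Other normalizations differ from it by a unit and possibly by inversion on the group, and this does not affect our statements.

For $s\in\bZ_p$, let $\cL_s$ be the image of $\langle\bN\cdot\rangle^s\cL$ on $\cG$, and set
\[
L_p(f/K,\chi,s)=\int_\cG\chi\,d\cL_s.
\]
The Taylor coefficients of $\cL_s$ at any point are bounded measures on $\cG$. For $\chi$ of finite order, the root number of $L(f/K,\chi,s)$ is $-(-1)^\nu$. Hence $\cL_0=0$ when $\nu$ is even.

\section{Eisenstein symbols of critical slope}\label{sec:eis}

This section takes place over $\bQ$, and involves $f$ only through the even integer $j$.

\subsection{Overconvergent symbols}

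Let $\cA_m$ be the Banach space of functions on $\bZ_p$ that are analytic on each closed disc of radius $p^{-m}$, and let $\cA=\bigcup_m\cA_m$. Given a continuous character $\sigma$ of $\bZ_p^\times$, a matrix $\gamma=\smat abcd\in{\rm GL}_2(\bZ_p)$ with $p\mid c$ acts on $\cA$ by
\[
(g|\gamma)(t)=\sigma\Bigl(\frac{(ct+d)^2}{\det\gamma}\Bigr)g(\gamma t).
\]
Write $\cD_\sigma$ for the dual of $\cA$, and $\cD_{\sigma,m}$ for the dual of $\cA_m$ when $\cA_m$ is stable.

For square-free $M$ prime to $p$, let $\Gamma_M$ be the group of matrices in ${\rm GL}_2(\bZ)$ with $Mp\mid c$. Note that determinant $-1$ is allowed. We write $\Symb_M(\cC,\cdot)$ for the $\Gamma_M$-invariant symbols on $\cC\subseteq\bP^1(\bQ)$, and omit $\cC$ when it is all of $\bP^1(\bQ)$. The \emph{type} of a cusp is the greatest common divisor of $M$ and its denominator, where $\infty$ has denominator $0$. We only use sets $\cC$ defined by a condition on the type. The operator $U=U_p$ is then given by
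\[
(U\Phi)\{r,r'\}(g)=\sum_{b=0}^{p-1}\Phi\Bigl\{\frac{r-b}p,\frac{r'-b}p\Bigr\}(g(pt+b)).
\]
On full symbols it commutes with traces, with $V_d=\smat d001^*$ for $p\nmid d$, and with the Atkin--Lehner involutions $W_\ell^*$ for $\ell\mid M$. If $\Phi$ has level prime to $\ell$, then $W_\ell^*\Phi=V_\ell\Phi$. The Mellin transform
\[
\cM(\Phi,s)=\Phi\{0,\infty\}\bigl(1_{\bZ_p^\times}(t)\,\sigma(t)\langle t\rangle^s\bigr)
\]
is analytic in $s\in\bZ_p$, and
\begin{equation}\label{eq:MV}
\cM(V_d\Phi,s)=\langle d\rangle^{-s}\cM(\Phi,s).
\end{equation}

From now on $\kappa$ is a nontrivial character of $\bZ_p^\times$ of $p$-power order, with conductor $p^m$. Thus $m\geqslant2$, $\kappa$ is even, and $\kappa^2$ also has conductor $p^m$. ``Almost all $\kappa$'' means all but finitely many such characters. For a prime $\ell\neq p$, the map $\kappa\mapsto\kappa(\ell)$ has finite fibres. Put
\[
\sigma(t)=\kappa(t)t^j,\qquad\tau(t)=\kappa(t)t^{-j-1},\qquad\theta(t)=\kappa(t)t^{-j}.
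\]
The character $\sigma$ is even and $\tau$ is odd.

The operator $U$ is compact on the Banach space $\Symb_M(\cD_{\sigma,m})$. By Riesz theory \cite{Se}, the projector $e$ onto its generalized eigenspace for the eigenvalue $p^{2j+1}$ is a limit of polynomials in $U$. Since $U$ improves the radius of analyticity, the image of $e$ is also the corresponding generalized eigenspace in $\Symb_M(\cD_\sigma)$; cf.\ \cite{PS}.

Let $P$ be the space of polynomials of degree at most $2j$. It is stable under the subgroup $\Gamma_M'\subseteq\Gamma_M$ defined by $p^m\mid c$. Restriction to $P$ gives a $U$-equivariant map $\rho$ to the finite-dimensional space of $\Gamma_M'$-invariant symbols with values in $P^\vee$, which we call \emph{classical}. We choose the matrices $W_\ell$ with lower left entry divisible by $Mp^m$, so that $\rho$ commutes with them.

\begin{lem}\label{lem:theta}
Let $\Theta:\cD_\tau\to\cD_\sigma$ be the transpose of $(d/dt)^{2j+1}$. Suppose that $\Phi\in\Symb_M(\cC,\cD_\sigma)$ is killed by a power of $U-p^{2j+1}$ and that $\rho\Phi=0$. Then $\Phi=\Theta\Xi$ for some $\Xi\in\Symb_M(\cC,\cD_\tau)$ killed by a power of $U-1$.
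\end{lem}

\begin{proof}
By Bol's identity $\Theta$ is equivariant, and $U\Theta=p^{2j+1}\Theta U$. The operator $(d/dt)^{2j+1}$ is surjective on $\cA$. So $\Theta$ is injective, and its image is the annihilator of the functions that lie locally in $P$. For each $n$ we have $\Phi=U^n\Phi_n$, where $\Phi_n$ is a polynomial in $U$ applied to $\Phi$. Then $\rho\Phi_n=0$, and the formula for $U^n$ shows that $\Phi$ kills every function given on each coset of $p^n\bZ_p$ by an element of $P$.
\end{proof}

\subsection{Classical symbols}

A \emph{boundary symbol} is a classical symbol of the form $\{r,r'\}\mapsto B(r')-B(r)$, with $B:\bP^1(\bQ)\to P^\vee$ equivariant under $\Gamma_M'$. Since $P^\vee$ has no invariants, we may identify it with $B$. The functional $B(\infty)$ is invariant under translation, so it is a multiple of the functional $\lambda$ that gives the coefficient of $t^{2j}$. Let $B_1$ be the boundary symbol of level $M=1$ supported on the orbit of $\infty$, with $B_1(\infty)=\lambda$.

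\begin{lem}\label{lem:classical}\hfill
\begin{enumerate}
\item The generalized $p^{2j+1}$-eigenspace of $U$ on classical symbols consists of the boundary symbols supported on the cusps with $\ord_p(r)\leqslant-m$, and $U$ is scalar on it. All other eigenvalues have smaller complex absolute value.
\item An element $B$ of this space with given eigenvalues under the $W_\ell^*$, $\ell\mid M$, is determined by $B(\infty)$.
\item For square-free $d$ prime to $p$ we have $(V_dB_1)(r)=\prod_{\ell\mid d}\theta(\ell)^{\pm1}\cdot B_1(r)$, with exponent $+1$ exactly when $\ell$ divides the denominator of $r$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Eichler--Shimura isomorphism, the eigenvalues of $U$ on the quotient by the boundary symbols come from cusp forms of weight $2j+2$, level $Mp^m$ and character $\kappa^{\pm2}$. They have absolute value $p^{j+1/2}$.

Let $r=a/c$ be in lowest terms, with $0<i=\ord_p(c)<m$. Its stabilizer contains
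\[
\smat{1-acn}{a^2n}{-c^2n}{1+acn},\qquad n=Mp^{m-1-i}.
\]
This matrix acts on $P$ as a unipotent operator times $\kappa^2(1+acn)\neq1$. So every boundary symbol vanishes at $r$. The $W_\ell$ permute transitively the $\Gamma_M'$-orbits with $\ord_p(r)\leqslant-m$, and also those with $\ord_p(r)\geqslant0$. Finally, $(UB)(\infty)=p^{2j+1}B(\infty)$. Also $(UB)(0)=B(0)$, because $B(0)$ is a multiple of evaluation at $0$ and $B(-b/p)=0$ for $p\nmid b$. This proves (1) and (2).

For (3) we may assume $r=\gamma\infty$ with $\gamma\in\Gamma_1'$. Let $d_1$ be the greatest common divisor of $d$ and the denominator of $r$. Then $\smat d001\gamma=\gamma_1b$, with $\gamma_1\in\Gamma_1'$ and $b$ upper triangular with diagonal $(d_1,d/d_1)$. Hence $(V_dB_1)(r)=\gamma b^{-1}\lambda=\theta(d_1^2/d)B_1(r)$.
\end{proof}

For $\Phi\in\Symb_M(\cD_{\sigma,m})$, the symbol $\rho e\Phi$ is the projection of $\rho\Phi$ to the space in (1). We define the \emph{Eisenstein coefficient} $\bc(\Phi)$ by $(\rho e\Phi)(\infty)=\bc(\Phi)\lambda$.

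\subsection{Ordinary partial symbols}

In this subsection $\tau$ may be any odd continuous character of $\bZ_p^\times$.

\begin{lem}\label{lem:hida}
Let $\cC$ be obtained from $\bP^1(\bQ)$ by removing the cusps of $b$ of the types. For all but finitely many odd $\tau$, the generalized $1$-eigenspace of $U$ on $\Symb_M(\cC,\cD_\tau)$ has dimension at most $b$.
\end{lem}

\begin{proof}
We use Hida's control argument. The group ${\rm Div}^0\cC$ is finitely generated over the group ring of any finite index subgroup of $\Gamma_M$. So the values of a symbol are uniformly bounded on $\cA_{m'}$, for any fixed large $m'$. If $\Xi$ is a generalized $1$-eigenvector, the symbols $U^{-n}\Xi$ form a bounded subset of a finite-dimensional space. Writing $\Xi=U^n(U^{-n}\Xi)$, we see that $\Xi$ takes values in bounded measures, and that it vanishes if their total masses all vanish.

Let $\Lambda=\bZ_p[[\bZ_p^\times]]$. For a continuous $\Lambda$-algebra $R$ of finite cardinality, put
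\[
X(R)=C(\bZ_p,R)\otimes_{\bZ[\Gamma_M]}{\rm Div}^0\cC,
\]
where $\Gamma_M$ acts on the locally constant functions $C(\bZ_p,R)$ through the tautological character. The formation of $X(R)$ commutes with base change. Each element is carried by a power of $U$ into the submodule generated by $1\otimes{\rm Div}^0\cC$. This submodule is $U$-stable, and it is finite because a finite index subgroup fixes $1$. So $X(R)$ is the direct sum of a finite module $X(R)^{\rm ord}$ on which $U$ is invertible and a module on which $U$ is locally nilpotent.

By Nakayama's lemma, the limit $\mathbf X$ of the $X(R)^{\rm ord}$ over the finite quotients of $\Lambda$ is generated by a finite number $n_0$ of elements. The eigenspace in the statement is dual to the fibre at $\tau$ of $\mathbf X/(U-1)^{n_0}\mathbf X$. On each component of weight space, the dimension of this fibre takes its minimum at all but finitely many points. It therefore suffices to prove the bound for $\tau(t)=t^i$, with $i$ odd and positive.

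For such $\tau$, the eigenspace injects into the symbols on $\cC$ with values in the dual of the polynomials of degree at most $2i$. That space has a $U$-stable filtration with three pieces.

The first piece consists of boundary symbols, and it is zero. Indeed, $\smat{-1}001$ acts by $\tau(-1)=-1$ on their values at $0$ and $\infty$, and the other cusps are reached by Atkin--Lehner involutions. The second piece is contained in parabolic cohomology, where the eigenvalues of $U$ have absolute value $p^i$ or $p^{i+1/2}$. The third is contained in the space of Eisenstein series of weight $2i+2$ on $\Gamma_0(Mp)$ whose constant terms vanish on $\cC$. This space is spanned by the two $p$-stabilizations of $b$ Eisenstein series of level $M$, so $1$ and $p^{2i+1}$ each occur in it with multiplicity $b$.
\end{proof}

Fix distinct primes $\ell_1,\ell_2\neq p$. Let $\cC_0$ be the complement of the set of cusps whose denominator is divisible by $\ell_1$ and prime to $\ell_2$. It contains $0$ and $\infty$, and it omits one type at level $\ell_1\ell_2$. The next lemma is an instance of the Shintani cocycle; see \cite{So,St}.

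\begin{lem}\label{lem:shintani}
There are Iwasawa functions $\zeta_1$ and $\zeta_2$, each with only finitely many zeros among the odd characters, with the following property. For each odd $\tau$ there is $\Xi_\tau\in\Symb_{\ell_1\ell_2}(\cC_0,\cD_\tau)$ such that
\[
U\Xi_\tau=\Xi_\tau,\qquad\cM(\Xi_\tau,s)=\zeta_1(\tau\langle\cdot\rangle^s)\,\zeta_2(\tau\langle\cdot\rangle^{-s}).
\]
\end{lem}

\begin{proof}
For a column vector $w=(w_1,w_2)\in\bZ^2$, set
\[
\varphi(w)=(1-\ell_21_{\ell_2\mid w_1})\cdot1_{\ell_2\mid w_2}\cdot(1-\ell_11_{\ell_1\mid w_2}).
\]
This function is invariant under integral matrices that are upper triangular and invertible modulo $\ell_1\ell_2$. Let $u$ be a primitive vector with $u_1/u_2\in\cC_0$, so that $\ell_1\nmid u_2$ or $\ell_2\mid u_2$. Then for all $w$,
\begin{equation}\label{eq:line}
\sum_{n\bmod\ell_1\ell_2}\varphi(w+nu)=0.
\end{equation}

For distinct $r,r'\in\cC_0$, with primitive vectors $u,u'$, consider the rational function of $q=(q_1,q_2)$ given by
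\[
F\{r,r'\}={\rm sgn}\det(u',u)\sum_{w\in\bZ^2\cap(\mathbf R_{\geqslant0}u+\mathbf R_{\geqslant0}u')}\varphi(w)q^w.
\]
Here the two boundary rays have weight $\frac12$ and the origin has weight $\frac14$. The generating function of a rational cone that contains a line is zero. It follows that, modulo constants, $F$ is independent of the signs of $u$ and $u'$ and is a symbol.

We can write $F\{r,r'\}$ with denominator $(1-q^{\ell_1\ell_2u})(1-q^{\ell_1\ell_2u'})$ and with numerator a weighted sum over a parallelogram. By \eqref{eq:line}, the numerator is divisible by $1-q^u$ and by $1-q^{u'}$, which are coprime. Since $p\nmid2\ell_1\ell_2$, we conclude that $F\{r,r'\}\in\bZ_p[[q_1-1,q_2-1]]$. It is therefore a measure on $\bZ_p^2$, and constants correspond to measures supported at the origin. Define
\[
\Xi_\tau\{r,r'\}(g)=\int_{\bZ_p\times\bZ_p^\times}\tau(w_2)^2g(w_1/w_2)\,dF\{r,r'\}.
\]
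For $\gamma\in\Gamma_{\ell_1\ell_2}$, the measure $F\{\gamma r,\gamma r'\}$ is $\det\gamma$ times the image of $F\{r,r'\}$ under $\gamma$. As $\tau$ is odd, $\Xi_\tau$ is invariant. The part of $F\{r,r'\}$ with $w_1\equiv bw_2\pmod p$ is the image of $F\{\frac{r-b}p,\frac{r'-b}p\}$ under $\smat pb01$, and this gives $U\Xi_\tau=\Xi_\tau$.

Finally, $F\{0,\infty\}$ is the product of two regularized Kubota--Leopoldt measures. Their Mellin transforms $\zeta_1$ and $\zeta_2$ on $\bZ_p^\times$ take at $t^i$, for $i\geqslant1$, the values
\[
(1-\ell_2^{i+1})(1-p^i)\zeta(-i)\qquad\textrm{and}\qquad\ell_2^i(1-\ell_1^{i+1})(1-p^i)\zeta(-i).
\]
These are nonzero for odd $i$, so neither function vanishes identically on an odd component.
\end{proof}

\subsection{The critical Mellin transform}

\begin{thm}\label{thm:eis}
Fix $M$ and $s_1\in\bZ_p$. For almost all $\kappa$ there is an analytic function $Z_\kappa$ on $\bZ_p$ with the following properties.
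\begin{enumerate}
\item If $M'\mid M$ and $\Phi\in\Symb_{M'}(\cD_{\sigma,m})$ satisfies $W_\ell^*\Phi=\omega_\ell\Phi$ with $\omega_\ell=\pm1$ for all $\ell\mid M'$, then
\[
\cM(e\Phi,s)=\bc(\Phi)\,Z_\kappa(s)\prod_{\ell\mid M'}\frac{1+\omega_\ell\langle\ell\rangle^{-s}}{1+\omega_\ell\theta(\ell)}.
\]
\item $\ord_{s=s_1}Z_\kappa(s)\leqslant\ord_{s=s_1}\prod_{i=-j}^{j}(s+i)$.
\end{enumerate}
\end{thm}

\begin{proof}
After discarding finitely many $\kappa$, we may assume that:
\begin{itemize}
\item the bound of Lemma~\ref{lem:hida} holds at $\tau$, both for $\bP^1(\bQ)$ at level $M$ and for $\cC_0$ at level $\ell_1\ell_2$;
\item $\theta(\ell)^2\neq1$ for all $\ell\mid M\ell_1\ell_2$;
\item $\cM(\Xi_\tau,s_1)\neq0$.
\end{itemize}
By Lemmas~\ref{lem:theta} and \ref{lem:hida}, the map $\rho$ is then injective on $e\,\Symb_M(\cD_{\sigma,m})$. For $\Phi$ as in (1), Lemma~\ref{lem:classical} gives
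\begin{equation}\label{eq:old}
\rho e\Phi=\bc(\Phi)\prod_{\ell\mid M'}\frac{1+\omega_\ell V_\ell}{1+\omega_\ell\theta(\ell)}\,B_1.
\end{equation}
If $\bc(\Phi)=0$ for all such $\Phi$, we may take $Z_\kappa=1$. Otherwise, choose $\Phi$ with $\bc(\Phi)\neq0$ and take the trace of $e\Phi$ to $\Gamma_1$, using coset representatives in $\Gamma_1'$. By Lemma~\ref{lem:classical}(3), the trace turns each factor $1+\omega_\ell V_\ell$ in \eqref{eq:old} into the scalar
\[
\ell+1+\omega_\ell\bigl(\theta(\ell)+\ell\theta(\ell)^{-1}\bigr)=\bigl(1+\omega_\ell\theta(\ell)\bigr)\bigl(1+\omega_\ell\ell\theta(\ell)^{-1}\bigr)\neq0.
\]
So there is $\cE\in e\,\Symb_1(\cD_{\sigma,m})$ with $\rho\cE=B_1$. Put $Z_\kappa(s)=\cM(\cE,s)$. By injectivity, \eqref{eq:old} remains true with $e\Phi$ and $\cE$ in place of $\rho e\Phi$ and $B_1$. Now (1) follows from \eqref{eq:MV}.

For (2), consider
\[
\cE'=(V_{\ell_1}-\theta(\ell_1)^{-1})(V_{\ell_2}-\theta(\ell_2))\,\cE.
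\]
By Lemma~\ref{lem:classical}(3), the boundary symbol $\rho\cE'$ vanishes at the cusps of $\cC_0$ and is nonzero at $r_0=1/(\ell_1p^m)$. By Lemmas~\ref{lem:theta}, \ref{lem:hida} and \ref{lem:shintani}, the restriction of $\cE'$ to $\cC_0$ equals $C\,\Theta\Xi_\tau$ for some constant $C$.

We claim that $C\neq0$. Otherwise $\cE'$ vanishes on $\cC_0$, and so the distribution $\cE'\{\infty,r_0\}$ is fixed by the stabilizer of $r_0$ in $\Gamma_{\ell_1\ell_2}$. Write $r_0=\gamma\infty$ with $\gamma\in\Gamma_1'$. Then $\gamma^{-1}\cE'\{\infty,r_0\}$ is invariant under $t\mapsto t+\ell_1\ell_2$. Every polynomial has the form $g(t+\ell_1\ell_2)-g(t)$ for a polynomial $g$, so this distribution kills $P$. That contradicts $\rho\cE'\{\infty,r_0\}\neq0$.

Taking Mellin transforms now gives
\[
\bigl(\langle\ell_1\rangle^{-s}-\theta(\ell_1)^{-1}\bigr)\bigl(\langle\ell_2\rangle^{-s}-\theta(\ell_2)\bigr)Z_\kappa(s)=C\prod_{i=-j}^j(s+i)\cdot\cM(\Xi_\tau,s),
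\]
and (2) follows.
\end{proof}

\section{The first moment}

\subsection{Restriction to $\bQ$}

We keep $\kappa$, $m$ and $\sigma$ as above. For $n\geqslant m$ and $z=u+v\delta\in\cO_p$, put
\[
\xi_n(z)=\begin{cases}\kappa(v/p^n)^{-1}&\textrm{if }v\in p^n\bZ_p^\times,\\0&\textrm{otherwise.}\end{cases}
\]
On the support of $\xi_n$, the numbers $x=u+v\delta$ and $y=u-v\delta$ are distinct and lie in the closed disc of radius $p^{-m}$ about $u$. For $g\in\cA_m$ we may therefore define there
\[
\tilde g(x,y)=\binom{2j}{j}^{-1}(x-y)^{2j+1}\,{\rm Res}_{t=x}\frac{g(t)\,dt}{(t-x)^{j+1}(t-y)^{j+1}}.
\]
This is a fixed rational linear combination of the functions $(x-y)^ig^{(i)}(x)$ with $0\leqslant i\leqslant j$, and $\tilde1=1$.

Substituting $\gamma t$ for $t$ in the residue shows that $g\mapsto\tilde g$ carries the action
\[
g\longmapsto(\det\gamma)^{-j}(ct+d)^{2j}g(\gamma t)
\]
of a rational matrix to the action \eqref{eq:actK}. In particular it commutes with affine substitutions, and it sends $(t-r)^{2j}$ to $(x-r)^j(y-r)^j$ for $r\in\bQ$. So it maps $P$ to $P_K$.

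For $d\mid D_0$ and $r,r'\in\bP^1(\bQ)$, set
\[
\Phi_{d,n}\{r,r'\}(g)=\int_{\cO_p}\xi_n\,\tilde g\;d\Psi_\fd\{r,r'\},\qquad\Phi_d=\Phi_{d,m}.
\]

\begin{lem}\label{lem:res}
The symbol $\Phi_{d,n}$ lies in $\Symb_{Nd}(\cD_{\sigma,m})$, and has the Atkin--Lehner signs $\omega_\ell$ of Proposition~\ref{prop:bianchi}(2). Moreover, $U\Phi_{d,n}=\alpha^2\Phi_{d,n+1}$.
\end{lem}

\begin{proof}
Let $\gamma$ be a rational matrix in ${\rm GL}_2(\bZ_p)$ with bottom row $(c_0,d_0)$, where $p\mid c_0$. The coordinate $v$ of $\gamma z$ is $v\det\gamma/\bN(c_0z+d_0)$. Since $n\geqslant m$, we get
\begin{equation}\label{eq:xi}
\xi_n(\gamma z)=\kappa\bigl((c_0u+d_0)^2/\det\gamma\bigr)\,\xi_n(z).
\end{equation}
Thus $(\xi_n\tilde g)|\gamma=\xi_n\cdot\widetilde{g|\gamma}$, where $g|\gamma$ is taken in weight $\sigma$. The first two assertions now follow from the corresponding properties of $\Psi_\fd$.

For the last assertion, apply property (3) of $\Psi_\fd$ to $\xi_{n+1}\tilde g$, with representatives $b=b_1+b_2\delta$ for $0\leqslant b_1,b_2<p$. The function $\xi_{n+1}(pz+b)$ equals $\xi_n(z)$ if $b_2=0$, and it vanishes otherwise.
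\end{proof}

The next result expresses averages of $L_p(f/K,\chi,s)$ over the branches above $\chi_0$ in terms of the symbols $\Phi_d$.

\begin{prop}\label{prop:moment}
Let $\chi_0$ be a character of $\Delta_0$. For each $n\geqslant m$ there is a continuous function $H_{n,s}$ on $\cG$, depending analytically on $s\in\bZ_p$ and transforming under $\Delta_0$ by $\chi_0$, such that
\[
\alpha^{2(n-m)}\int_\cG H_{n,s}\,d\cL_s=\sum_{d\mid D_0}\chi_0(\fd)\langle d\rangle^s\,\cM(U^{n-m}\Phi_d,2s).
\]
\end{prop}

\begin{proof}
Let $g_s=1_{\bZ_p^\times}\sigma\langle\cdot\rangle^{2s}$. On the support of $\xi_n$, the element $z$ is a unit if and only if $u$ is. In that case $\tilde g_s=\kappa(u)\,x^j\langle x\rangle^{2s}R(s,y/x)$ for a fixed polynomial $R$. Hence
\[
\xi_n\tilde g_s=h_{n,s}(z)\langle\bN z\rangle^s(\bN z)^{j/2},\qquad h_{n,s}(z)=1_{\cO_p^\times}(z)\,\kappa(u)\xi_n(z)\,(x/y)^{s+j/2}R(s,y/x).
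\]
Here $x/y\equiv1\pmod{p^m}$, so $h_{n,s}$ is analytic in $s$. It is invariant under multiplication by $\bZ_p^\times$. Its average over $\cO_K^\times$ is therefore a function $\bar h_{n,s}$ on the open subgroup $\cO_p^\times/\bZ_p^\times\cO_K^\times$ of $\cG$, which we extend by zero. By the definition of $\cL_s$,
\[
\langle d\rangle^s\cM(\Phi_{d,n},2s)=\langle d\rangle^s\int h_{n,s}(z)\langle\bN z\rangle^s\,d\mu_\fd(z)=\int_\cG\bar h_{n,s}(\fd^{-1}\gamma)\,d\cL_s(\gamma).
\]
Take $H_{n,s}(\gamma)=\sum_{d\mid D_0}\chi_0(\fd)\bar h_{n,s}(\fd^{-1}\gamma)$ and apply Lemma~\ref{lem:res}.
\end{proof}

\subsection{The Eisenstein coefficient}

\begin{prop}\label{prop:c}
We have $\bc(\Phi_1)\neq0$, and for $d\mid D_0$,
\[
\bc(\Phi_d)=\bc(\Phi_1)\prod_{\ell\mid d}\frac{\ell^{1-k/2}a_\ell\,\theta(\ell)}{\ell+\theta(\ell)}.
\]
\end{prop}

\begin{proof}
The function $\xi_m$ has period $p^{2m}$. So by \eqref{eq:Psi}, the classical symbol $\phi=\rho\Phi_d$ has algebraic values, and we may compute $\bc(\Phi_d)$ over $\bC$. Put
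\[
R_d(s)=\sum_{n\geqslant1,\ p\nmid n}\kappa(n)A_\fd(n)n^{-s},
\]
which converges absolutely for ${\rm Re}(s)>k$. We first show that
\begin{equation}\label{eq:cR}
\bc(\Phi_d)=C\lim_{s\to0^+}R_d(2k-2+s).
\end{equation}
Throughout the proof, $C$ denotes various nonzero constants independent of $d$.

Let $\hat\xi(\beta)=\sum_{b\in\cO_K/p^{2m}}\xi_m(b)\be(-\beta b/p^{2m})$, and write $b=u+v\delta$. Summing over $u$ shows that $\hat\xi(\beta)=0$ unless $p^{2m}$ divides ${\rm Tr}(\beta/\delta)$. For $n\in\bZ$ the sum over $v$ is a Gauss sum, so $\hat\xi(n)=C\kappa(n)$, with $\kappa$ extended by zero.

\emph{The case $k\geqslant4$.} Put $G(r)=\phi\{r,\infty\}((t-r)^{2j})$. By Lemma~\ref{lem:classical}(1),
\[
\bc(\Phi_d)=\lim_{n\to\infty}p^{-n(2j+1)}(U^n\phi)\{0,\infty\}(t^{2j})=\lim_{n\to\infty}p^{-n}\sum_{r\in p^{-n}\bZ/\bZ}G(r),
\]
the limits being taken in $\bC$. By \eqref{eq:Psi} and Proposition~\ref{prop:bianchi}(4) with $i=j$,
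\[
G(r)=C\sum_{\beta\neq0}\frac{A_\fd(\beta)\hat\xi(\beta)}{\bN\beta^{k-1}}\,\be(\beta r/p^{2m}).
\]
Since $k\geqslant4$, this Fourier series converges absolutely. The limit is therefore its constant term, which is the sum over $\beta\in\bZ$. This gives \eqref{eq:cR}.

\emph{The case $k=2$.} Now $\phi$ is obtained by integrating the restriction $\varpi'$, to the half-plane $\{(r,h):r\in\mathbf R\}$, of the form
\[
\alpha^{-4m}\sum_{b\in\cO_K/p^{2m}}\xi_m(b)\,\smat{1}{-b}0{p^{2m}}^*\varpi_\fd.
\]
By \eqref{eq:coset} and \eqref{eq:xi}, the form $\varpi'$ transforms under $\Gamma_0(Ndp^m)$ by the nontrivial character $\kappa^2$.

Write $\phi$ as the sum of a boundary symbol $B$ and the period symbol of a form $\varpi''$, where $\varpi''$ is a sum of holomorphic and antiholomorphic cusp forms with the same character. Then $\varpi'-\varpi''=dJ$, for a function $J$ that extends continuously to the cusps with values $B(r)$. It transforms by $\kappa^2$, because $dJ$ and $B$ do. So $J$ is a continuous function of mean zero on $X_1(Ndp^m)$.

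Let $J_0(h)=\int_0^1J(r,h)\,dr$. As $h\to\infty$, $J_0(h)$ tends rapidly to $B(\infty)=\bc(\Phi_d)$. As $h\to0$ it tends to $0$, by the equidistribution of closed horocycles \cite{Sa}. It follows that
\[
\int_0^\infty J_0'(h)h^s\,dh=s\int_0^\infty\bigl(\bc(\Phi_d)-J_0(h)\bigr)h^{s-1}dh\longrightarrow\bc(\Phi_d)\qquad(s\to0^+).
\]
The form $\varpi''$ has no constant term. So \eqref{eq:bessel} gives
\[
J_0'(h)=C\sum_{n\geqslant1}\kappa(n)A_\fd(n)\,hK_0(C'nh),\qquad C'=4\pi/(p^{2m}\sqrt D).
\]
For $s>0$, the first integral above thus equals $C(2/C')^s\,\Gamma(1+s/2)^2R_d(2+s)$. This proves \eqref{eq:cR} in weight two.

\emph{The Euler product.} For $\ell\nmid Np$, let $\alpha_\ell,\beta_\ell$ be the roots of the Hecke polynomial of $f$ at $\ell$, and put $X=\kappa(\ell)\ell^{-s}$. Whether $\ell$ is split, inert or ramified, the Euler factor of $R_1$ at $\ell$ is
\[
\frac{1-\ell^{2k-2}X^2}{(1-\alpha_\ell^2X)(1-\ell^{k-1}X)(1-\beta_\ell^2X)(1-\epsilon(\ell)\ell^{k-1}X)}.
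\]
For $\ell\mid N$ it is $(1-\ell^{k-2}X)^{-1}$. All these factors are finite and nonzero at $s=2k-2$.

If $k\geqslant4$, the product converges absolutely at that point, so $\bc(\Phi_1)\neq0$. If $k=2$, then up to finitely many such factors
\[
R_1(s)=\frac{L({\rm Sym}^2f\otimes\kappa,s)\,L(\epsilon\kappa,s-1)}{L(\kappa^2,2s-2)}.
\]
The symmetric square of $f$ is cuspidal \cite{GJ}, so the first factor is finite and nonzero at the edge $s=2$ of its critical strip \cite{JS}. The same holds for the other two factors, as $\epsilon\kappa$ is odd. Again $\bc(\Phi_1)\neq0$.

Finally, let $\ell\mid d$. In passing from $R_1$ to $R_d$, the factor $\sum_{i\geqslant0}a_{\ell^{2i}}X^i$ is replaced by $\ell^{k/2}\sum_{i\geqslant1}a_{\ell^{2i-1}}X^i$. The ratio is $\ell^{k/2}a_\ell X/(1+\ell^{k-1}X)$, and $X=\theta(\ell)\ell^{-k}$ at $s=2k-2$. This gives the stated formula.
\end{proof}

\subsection{Main results}

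\begin{proof}[Proof of Theorem~A]
In case (1) put $s_0=0$ and $o=1+\nu$. In case (2) put $o=0$. On a given branch, each Taylor coefficient of $L_p(f/K,\chi,s)$ at $s_0$ is an Iwasawa function of $\chi$, so it is either zero or has finitely many zeros. Suppose the theorem is false. Then the coefficients of order at most $o$ vanish on every branch above $\chi_0$. As measures on $\cG$, they kill every continuous function that transforms under $\Delta_0$ by $\chi_0$.

By Proposition~\ref{prop:moment}, for every $\kappa$ and every $n\geqslant0$ the function
\[
\sum_{d\mid D_0}\chi_0(\fd)\langle d\rangle^s\,\cM(U^n\Phi_d,2s)
\]
then vanishes to order greater than $o$ at $s_0$. All the $\Phi_d$ lie in $\Symb_{ND_0}(\cD_{\sigma,m})$. On this space the Taylor coefficients of $\cM$ are continuous, and $e$ is a limit of polynomials in $U$. Hence
\[
I_\kappa(s)=\sum_{d\mid D_0}\chi_0(\fd)\langle d\rangle^s\,\cM(e\Phi_d,2s)
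\]
also vanishes to order greater than $o$ at $s_0$.

Apply Theorem~\ref{thm:eis} with $M=ND_0$ and $s_1=2s_0$. Together with Lemma~\ref{lem:res} and Proposition~\ref{prop:c}, it gives for almost all $\kappa$
\begin{equation}\label{eq:main}
\begin{split}
I_\kappa(s)=\bc(\Phi_1)\,Z_\kappa(2s)&\prod_{\ell\mid N}\frac{1+\epsilon(\ell)\langle\ell\rangle^{-2s}}{1+\epsilon(\ell)\theta(\ell)}\\
\times&\prod_{\ell\mid D_0}\biggl(1+\chi_0(\fl)\,\frac{(\langle\ell\rangle^s+\langle\ell\rangle^{-s})\,\ell^{1-k/2}a_\ell\,\theta(\ell)}{(1+\theta(\ell))(\ell+\theta(\ell))}\biggr),
\end{split}
\end{equation}
with $\bc(\Phi_1)\neq0$.

At $s=s_0$, each factor of the last product is a rational function of $\theta(\ell)$ that takes the value $1$ at $0$. It is therefore nonzero for almost all $\kappa$. In case (1), $Z_\kappa(2s)$ has order at most $1$ at $s=0$. The product over $\ell\mid N$ has order exactly $\nu$ there, since $\log_p\ell\neq0$. In case (2), both are nonzero at $s_0$. So for almost all $\kappa$, the right side of \eqref{eq:main} has order at most $o$ at $s_0$. This is a contradiction.

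The last assertion of (1) follows because $\cL_0=0$ when $\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
We use Disegni's $p$-adic Gross--Zagier formula, namely \cite[Thm.~B]{D1} for $k=2$ and \cite[Thm.~B]{D2} in general. For $\chi$ of finite order, it expresses $\langle z_\chi,z_{\chi^{-1}}\rangle^{\rm cyc}$ as a nonzero multiple of $L_{p,1}(\chi)$ times a product of local toric periods, evaluated on the vectors that define the two Heegner classes. The formula requires $(f,\chi)$ to be ordinary and not exceptional. The latter condition holds because $p\nmid N$, so that $\alpha$ has complex absolute value $p^{(k-1)/2}$.

Since $\nu=0$, the local root numbers select the split quaternion algebra. By the theorem of Tunnell and Saito, the toric periods are then nonzero for a suitable choice of vectors. It remains to apply Theorem~A(1).
\end{proof}

\begin{proof}[Proof of Corollary~C]
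It suffices to show that $\Delta=\Delta_0$. As $p$ splits, the map $z\mapsto x/y$ identifies the kernel of the map from $\cG$ to the class group with $\bZ_p^\times/(\cO_K^\times)^2$.

For $(\bQ(i),5)$ and $(\bQ(\sqrt{-3}),7)$ the class group is trivial and $\Delta$ has order two. It is generated by the class of $1+i$ in the first case and of $\sqrt{-3}$ in the second.

For $p=3$, the torsion subgroup of the kernel is $\{\pm1\}$. It is generated by the class of $\delta\cO_K$, which is a product of ramified primes. By genus theory, the ramified primes generate the $2$-torsion of the class group, which here is the whole class group. Hence $\Delta=\Delta_0$ in this case too.
\end{proof}

\begin{thebibliography}{BuD}

\bibitem[AKS]{AKS} T.~Adachi, Y.~Katagiri and R.~Shii, \emph{A difference formula of $p$-adic height pairings via the Bloch--Kato logarithm map}, arXiv:2609.35626.

\bibitem[AH]{AH} A.~Agboola and B.~Howard, \emph{Anticyclotomic Iwasawa theory of CM elliptic curves}, with an appendix by K.~Rubin, Ann. Inst. Fourier \textbf{56} (2006).

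\bibitem[BD]{BD} J.~Bella\"iche and S.~Dasgupta, \emph{The $p$-adic $L$-functions of evil Eisenstein series}, Compos. Math. \textbf{151} (2015).

\bibitem[Be]{Be} D.~Bertrand, \emph{Propri\'et\'es arithm\'etiques de fonctions th\^eta \`a plusieurs variables}, in Lecture Notes in Math. \textbf{1068}, Springer, 1984.

\bibitem[BuD]{BuD} A.~Burungale and D.~Disegni, \emph{On the non-vanishing of $p$-adic heights on CM abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions}, Ann. Inst. Fourier \textbf{70} (2020).

\bibitem[BN]{BN} K.~B\"uy\"ukboduk and P.~Neamti, \emph{A proof of $p$-adic Gross--Zagier theorem via BDP formula}, arXiv:2604.13854.

\bibitem[BPS]{BPS} K.~B\"uy\"ukboduk, R.~Pollack and S.~Sasaki, \emph{$p$-adic Gross--Zagier formula at critical slope and a conjecture of Perrin-Riou}, preprint.

\bibitem[Ca]{Ca} F.~Castella, \emph{$p$-adic heights of Heegner points and Beilinson--Flach elements}, arXiv:1509.02761.

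\bibitem[CH]{CH} F.~Castella and M.-L.~Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. \textbf{370} (2018).

\bibitem[Co]{Co} C.~Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. \textbf{148} (2002).

\bibitem[CW]{CW} J.~Cremona and E.~Whitley, \emph{Periods of cusp forms and elliptic curves over imaginary quadratic fields}, Math. Comp. \textbf{62} (1994).

\bibitem[DD]{DD} H.~Darmon and S.~Dasgupta, \emph{Elliptic units for real quadratic fields}, Ann. of Math. \textbf{163} (2006).

\bibitem[D1]{D1} D.~Disegni, \emph{The $p$-adic Gross--Zagier formula on Shimura curves}, Compos. Math. \textbf{153} (2017).

\bibitem[D2]{D2} D.~Disegni, \emph{The universal $p$-adic Gross--Zagier formula}, Invent. Math. \textbf{230} (2022).

\bibitem[GJ]{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of ${\rm GL}(2)$ and ${\rm GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).

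\bibitem[Gh]{Gh} E.~Ghate, \emph{Critical values of the twisted tensor $L$-function in the imaginary quadratic case}, Duke Math. J. \textbf{96} (1999).

\bibitem[Ha]{Ha} S.~Haran, \emph{$p$-adic $L$-functions for modular forms}, Compositio Math. \textbf{62} (1987).

\bibitem[Hi]{Hi} H.~Hida, \emph{On the critical values of $L$-functions of ${\rm GL}(2)$ and ${\rm GL}(2)\times{\rm GL}(2)$}, Duke Math. J. \textbf{74} (1994).

\bibitem[Ho]{Ho} B.~Howard, \emph{The Iwasawa theoretic Gross--Zagier theorem}, Compos. Math. \textbf{141} (2005).

\bibitem[JS]{JS} H.~Jacquet and J.~Shalika, \emph{A non-vanishing theorem for zeta functions of ${\rm GL}_n$}, Invent. Math. \textbf{38} (1976).

\bibitem[LW]{LW} D.~Loeffler and C.~Williams, \emph{$p$-adic Asai $L$-functions of Bianchi modular forms}, Algebra Number Theory \textbf{14} (2020).

\bibitem[MR]{MR} B.~Mazur and K.~Rubin, \emph{Elliptic curves and class field theory}, Proceedings of the ICM (Beijing, 2002), Vol.~II.

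\bibitem[Ne]{Ne} J.~Nekov\'a\v r, \emph{On the $p$-adic height of Heegner cycles}, Math. Ann. \textbf{302} (1995).

\bibitem[PR]{PR} B.~Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques}, Invent. Math. \textbf{89} (1987).

\bibitem[PS]{PS} R.~Pollack and G.~Stevens, \emph{Critical slope $p$-adic $L$-functions}, J. Lond. Math. Soc. \textbf{87} (2013).

\bibitem[Sa]{Sa} P.~Sarnak, \emph{Asymptotic behavior of periodic orbits of the horocycle flow and Eisenstein series}, Comm. Pure Appl. Math. \textbf{34} (1981).

\bibitem[Sc]{Sc} P.~Schneider, \emph{$p$-adic height pairings I}, Invent. Math. \textbf{69} (1982).

\bibitem[Se]{Se} J.-P.~Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES \textbf{12} (1962).

\bibitem[So]{So} D.~Solomon, \emph{Algebraic properties of Shintani's generating functions: Dedekind sums and cocycles on ${\rm PGL}_2(\bQ)$}, Compositio Math. \textbf{112} (1998).

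\bibitem[St]{St} G.~A.~Steele, \emph{The $p$-adic Shintani cocycle}, Math. Res. Lett. \textbf{21} (2014).

\bibitem[Te]{Te} N.~Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. \textbf{157} (2011).

\bibitem[Va]{Va} V.~Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke Math. J. \textbf{116} (2003).

\bibitem[Wi]{Wi} C.~Williams, \emph{$P$-adic $L$-functions of Bianchi modular forms}, Proc. Lond. Math. Soc. \textbf{114} (2017).

\end{thebibliography}

\end{document}
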